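\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Log del Pezzo surfaces and base change]
{Log del Pezzo surfaces under inseparable base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ok}{\overline{k}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
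\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that surfaces of del Pezzo type in characteristic $p\geq 7$ are geometrically of del Pezzo type, and that log del Pezzo pairs with standard coefficients are geometrically klt if $p\geq 13$. Both bounds are optimal. We deduce the Bertini theorem for klt fourfolds in characteristic $p\geq 13$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, the general fibres of a morphism from a klt variety are klt. Quasi-elliptic fibrations show that this is false in positive characteristic. The reason is that the generic fibre is defined over an imperfect field, and may acquire bad singularities over the algebraic closure. For del Pezzo fibrations, one expects this to happen only for small primes. Patakfalvi and Waldron proved that regular del Pezzo surfaces are geometrically normal if $p\geq 5$ (\cite{PW22}). Bernasconi and Tanaka proved that surfaces of del Pezzo type are geometrically integral if $p\geq 7$. They left open whether these surfaces are geometrically normal, even for large $p$ (\cite[Subsection 1.3]{BT22}).

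We answer their question in the following stronger form.

\begin{thm}[Theorem~\ref{t-main}]\label{intro-main}
Let $k$ be a field of characteristic $p\geq 7$. Let $X$ be a surface of del Pezzo type over $k$ with $H^0(X,\MO_X)=k$. Then $X_{\ok}$ is a surface of del Pezzo type. In particular, $X_{\ok}$ is normal and klt.
\end{thm}

For inductive arguments one also needs the boundaries produced by adjunction, whose coefficients are standard, i.e.\ of the form $1-\frac1m$.

\begin{thm}[Theorem~\ref{t-log}]\label{intro-log}
Let $k$ be a field of characteristic $p\geq 13$. Let $(X,\Delta)$ be a two-dimensional projective klt pair over $k$ with $H^0(X,\MO_X)=k$. Assume that $\Delta$ has standard coefficients and that $-(K_X+\Delta)$ is nef and big. Then $(X_{\ok},\Delta_{\ok})$ is klt.
\end{thm}

Theorem~\ref{intro-main} fails for every $p\leq 5$, and Theorem~\ref{intro-log} fails for every $p\leq 11$ (Subsection~\ref{ss-examples}).

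It follows that log Fano fibrations of relative dimension two have klt general fibres if $p\geq 7$ (Corollary~\ref{c-fibres}). Applying Theorem~\ref{intro-log} to the exceptional divisors of plt blowups, we also obtain a Bertini theorem.

\begin{thm}[Theorem~\ref{t-bertini}]\label{intro-bertini}
Let $X\subset\PP^N$ be a quasi-projective klt fourfold over an algebraically closed field of characteristic $p\geq 13$. Then a general hyperplane section of $X$ is klt.
\end{thm}

\subsection{Proofs of Theorem~\ref{intro-main} and Theorem~\ref{intro-log}}

We may assume that $k$ is separably closed. A suitable resolution $S$ of $X$ carries a klt boundary $B$ with $K_S+B\equiv 0$. By the minimal model program for excellent surfaces (\cite{Tan18}), $S$ is obtained from $\PP^2$ or a Hirzebruch surface by blowing up closed points. The boundary has multiplicity at least one at each centre.

A centre which is not $k$-rational is counted at least $p$ times in intersection numbers, whilst adjunction bounds the intersection of $B$ with a rational curve. Comparing the two, we show that only one kind of inseparable blowup occurs: locally, it creates a node in a reduced fibre of a family of curves. Hence $S_{\ok}$ has only singularities of type $A_n$. The same estimates show that geometrically non-reduced negative curves have small coefficients in $B$ (Theorem~\ref{t-structure}).

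On the other hand, a non-canonical point of a surface gives a curve with coefficient at least $\frac13$. In the presence of a boundary with standard coefficients, the corresponding number is $\frac16$. These numbers are the values of $\frac2{p-1}$ at $p=7$ and $p=13$.

\subsection{Related results}

For del Pezzo surfaces with canonical singularities, Theorem~\ref{intro-main} is known, even for $p\geq5$ (\cite[Theorem 1.6]{BT22}). We use this result to identify the end product of the minimal model program. The use of the Hurwitz formula for a $K$-positive multisection of degree at most five, as in Lemma~\ref{l-fibre}, also goes back to \cite{BT22}. For regular Mori fibre spaces over imperfect fields we refer to \cite{BFSZ}, for boundedness to \cite{BM24}, and for regular surfaces with nef anti-canonical divisor to \cite{WZ26}.

The Bertini theorem for klt threefolds is due to Sato and Takagi for $p>5$ (\cite{ST20}), and to Sato for $p>3$ (\cite{Sat23}). We are not aware of an earlier result for klt fourfolds. Our reduction to an ascent property of flat morphisms follows Cumino, Greco and Manaresi (\cite{CGM86}).

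\begin{rem}\label{r-bhutani}
On the way to Theorem~\ref{intro-bertini}, we extend the vanishing theorems of \cite{ABL22} and \cite{BK23} to imperfect fields (Subsection~\ref{ss-vanishing}). We do not claim these extensions as new. To our knowledge they are due to Bhutani \cite{Bhu25}, whose preprint we have not been able to consult. We deduce them here from Theorem~\ref{intro-main}.
\end{rem}

\section{Preliminaries}

\subsection{Notation}

\begin{itemize}
\item A \emph{variety} is an integral separated scheme of finite type over a field. Curves and surfaces are varieties. For singularities of pairs we follow \cite{Kol13}. Boundaries are effective $\Q$-divisors.
\item We write $\ok$ for an algebraic closure of $k$, and $X_{\ok}$, $\Delta_{\ok}$ for base changes. A pair $(X,\Delta)$ is \emph{geometrically klt} if $X_{\ok}$ is a normal variety and $(X_{\ok},\Delta_{\ok})$ is klt.
\item A \emph{weak log del Pezzo pair} is a two-dimensional projective klt pair $(X,\Delta)$ such that $-(K_X+\Delta)$ is nef and big. If such a $\Delta$ exists, then $X$ is \emph{of del Pezzo type}. By Kodaira's lemma, it is equivalent to require $-(K_X+\Delta)$ to be ample. Such a surface is $\Q$-factorial (\cite[Corollary 4.11]{Tan18}). Its minimal resolution and its normal projective birational contractions are again of del Pezzo type (\cite[Lemmas 2.7 and 2.9]{BT22}).
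\item Intersection numbers are taken over $k$. The \emph{degree} of a closed point $P$ is $[k(P):k]$. For a projective curve $C$ with normalisation $C^N$, we set $q_C:=\dim_kH^0(C^N,\MO_{C^N})$. Then $q_C$ divides $D\cdot C$ for every Cartier divisor $D$.
\item On a regular surface, $\mult_P$ denotes the $\m_P$-adic order, extended linearly to $\Q$-divisors. We often use the same letter for a curve and its birational transforms.
\item $\F_n$ is the Hirzebruch surface over $k$ with a section of self-intersection $-n\leq0$.
\end{itemize}

A surface is smooth over $k$ at each regular $k$-rational point, and at each point where some effective Cartier divisor through that point is smooth. We use these facts without further mention.

Until the end of Section~\ref{s-regular} we work under the following assumption.

\begin{assumption}\label{a-field}
The field $k$ is separably closed of characteristic $p\geq 7$.
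\end{assumption}

Then the degrees of closed points and the numbers $q_C$ are powers of $p$. We call a closed point \emph{inseparable} if it is not $k$-rational.

\subsection{Admissible pairs}

\begin{dfn}
A pair $(S,B)$ is \emph{admissible} if $S$ is a regular projective surface with $H^0(S,\MO_S)=k$, the pair $(S,B)$ is klt, $K_S+B\equiv0$, and $B\geq A$ for some effective ample $\Q$-divisor $A$. We write $b(C)$ for the coefficient of a curve $C$ in $B$.
\end{dfn}

\begin{lem}\label{l-admissible}
The following hold.
\begin{enumerate}
\item Let $(S,\Delta)$ be a weak log del Pezzo pair with $S$ regular and $H^0(S,\MO_S)=k$. Then there is an admissible pair $(S,B)$ such that $B-\Delta$ is effective and its support contains $\Supp\Delta$.
\item Let $(S,B)$ be admissible and let $g:S\to W$ be a birational morphism to a regular projective surface. Set $B_W:=g_*B$. Then $(W,B_W)$ is admissible and $K_S+B=g^*(K_W+B_W)$.
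\item In {\rm (2)}, if $g$ is not an isomorphism over $P\in W$, then $\mult_PB_W\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
We show (1). Write $-(K_S+\Delta)\sim_{\Q}H+D$, where $H$ is ample, $D$ is effective and $\Supp D\supset\Supp\Delta$. For small $\epsilon>0$, the pair $(S,\Delta+\epsilon D)$ is klt and $-(K_S+\Delta+\epsilon D)$ is ample. By \cite[Lemma 2.8]{BT22}, the latter divisor is $\Q$-linearly equivalent to some $A\geq0$ such that $B:=\Delta+\epsilon D+A$ is a klt boundary.

The assertion (2) follows from the negativity lemma and Nakai's criterion. In (3), $g$ factors through the blowup of $P$ (\cite[Section 9.2]{Liu02}), whose exceptional curve has coefficient $\mult_PB_W-1$ in $B$.
\end{proof}

We call a point $P$ as in (3) a \emph{centre} of $g$.

\subsection{Negative curves}

\begin{lem}\label{l-conic}
Let $C$ be a projective Gorenstein curve with $\deg\omega_C<0$. Then $C\simeq\PP^1_{k'}$ for a field $k'$ with $[k':k]=q_C$.
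\end{lem}

\begin{proof}
By \cite[Lemma 10.6]{Kol13}, $C$ is a conic over $k':=H^0(C,\MO_C)$. Over a separably closed field of odd characteristic, an integral conic is a projective line.
\end{proof}

\begin{lem}\label{l-curves}
Let $(S,B)$ be an admissible pair and let $C$ be a curve on $S$.
\begin{enumerate}
\item If $C^2<0$, then $C$ is a projective line over a field of degree $q_C$. For $n:=-C^2/q_C$, we have $K_S\cdot C=(n-2)q_C$ and $b(C)>1-\frac2n$.
\item If $K_S\cdot C>0$, then $C^2\leq-3q_C$ and $b(C)>\frac13$. Such a curve exists if $K_S^2\leq0$.
\item If $C\simeq\PP^1_k$, then $(B-b(C)C)\cdot C=2+(1-b(C))C^2$.
\item Assume that $C\simeq\PP^1_k$ and $C^2\leq-2$. If $E\neq C$ is a curve with $E^2\leq-2q_E$, then $C\cdot E\leq3$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\Delta:=B-A$, so that $-(K_S+\Delta)$ is ample. Let $c<1$ be the coefficient of $C$ in $\Delta$. If $C^2<0$, then
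$$(K_S+C)\cdot C<(K_S+cC)\cdot C\leq(K_S+\Delta)\cdot C<0.$$
Together with Lemma~\ref{l-conic}, this gives (1).

If $K_S\cdot C>0$, then $B\cdot C<0$, hence $C^2<0$ and (1) applies. If there is no such curve, then $-K_S$ is nef and big, hence $K_S^2>0$. Thus (2) holds. The assertion (3) is the adjunction formula.

We show (4). Assume that $s:=C\cdot E>0$, so that $s\geq q_E$. Let $e$ be the coefficient of $E$ in $\Delta$. We have
\begin{align*}
0>(K_S+\Delta)\cdot C&\geq-2-(1-c)C^2+es\geq es-2c,\\
0>(K_S+\Delta)\cdot E&\geq-2q_E-(1-e)E^2+cs\geq(c-2e)q_E.
\end{align*}
Hence $es<2c<4e$, and $s<4$.
\end{proof}

\subsection{Mori fibre spaces}

\begin{lem}\label{l-mfs}
Let $(S,B)$ be an admissible pair and let $\pi:S\to T$ be a $K_S$-Mori fibre space. Then either $S\simeq\PP^2_k$, or $\pi$ is a ruling $\F_n\to\PP^1_k$.
\end{lem}

\begin{proof}
Assume that $\dim T=0$. By \cite[Theorem 1.6]{BT22}, $S_{\ok}$ is a del Pezzo surface with canonical singularities. Its Picard number is one. As $S$ is regular and $p\geq7$, all the singularities of $S_{\ok}$ are of type $A_{p^e-1}$ (\cite[Theorem 6.1]{Sch08}).

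Suppose that $S_{\ok}$ is singular. Its minimal resolution has $9-K_S^2\leq8$ exceptional curves. Hence $p=7$, there is exactly one singular point, it is of type $A_6$, and $K_S^2=3$. The canonical class and the six exceptional curves then span a sublattice of finite index in a unimodular lattice. Its discriminant is $21$ up to sign, which is not a square. This contradiction shows that $S$ is a Severi--Brauer surface, hence $S\simeq\PP^2_k$.

Assume that $\dim T=1$. We have $H^1(S,\MO_S)=0$ by \cite[Theorem 1.7]{BT22}. Thus $H^1(T,\MO_T)=0$, and $T\simeq\PP^1_k$ by Lemma~\ref{l-conic}. The fibre over a closed point $t$ is of the form $mC$. By Lemma~\ref{l-conic}, $C$ is a projective line over a field containing $k(t)$, and
$$-2[k(t):k]=K_S\cdot mC=-2mq_C.$$
Hence the fibre is $\PP^1_{k(t)}$, and $\pi$ is smooth. By Tsen's theorem over $\ok$, the generic fibre is a conic with a point of odd degree. Thus $\pi$ has a section, and is a $\PP^1$-bundle.
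\end{proof}

\section{Regular surfaces of del Pezzo type}\label{s-regular}

Throughout this section, we fix an admissible pair $(S,B)$.

\subsection{Blowups of inseparable points}

We first describe a harmless kind of blowup (Lemma~\ref{l-nodal}). We then show in two situations that no other kind occurs (Lemma~\ref{l-section}, Lemma~\ref{l-fibre}).

\begin{lem}\label{l-nodal}
Let $U\to T$ be a smooth morphism from a surface to a smooth curve, and let $t\in T$ be a closed point of degree $q$. Let $U'\to U$ be a sequence of blowups, each of which is centred at a smooth $k(t)$-rational point of the fibre over $t$. Then the fibre $U'_t$ is reduced and has only $k(t)$-rational nodes. The surface $U'$ is smooth away from these nodes, and $U'_{\ok}$ has a singularity of type $A_{q-1}$ over each of them.
\end{lem}

\begin{proof}
Let $\xi$ be a uniformiser at $t$. The maximal ideal of a centre is of the form $(\xi,y)$, where $y$ defines an \'etale morphism to $T\times\mathbb A^1$. One chart of the blowup is smooth over $T$. The other is \'etale over $\{yv=\xi\}\subset T\times\mathbb A^2$. Over $\ok$, the function $\xi$ vanishes to order $q$.
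\end{proof}

\begin{lem}\label{l-section}
Let $S\to W$ be a birational morphism to a regular projective surface. Let $G\simeq\PP^1_k$ be a curve on $W$ with $G^2\leq4$, and let $P\in G$ be a closed point of degree $q>1$. Then the following hold.
\begin{enumerate}
\item If $\Gamma\neq G$ is a curve on $W$ through $P$, then $b(\Gamma)\leq\frac6q$.
\item If $E$ is a curve on $S$ lying over $P$, then $b(E)\leq\frac2q$.
\item Over a neighbourhood of $P$, the morphism $S\to W$ is as in Lemma~\ref{l-nodal}.
\end{enumerate}
\end{lem}

\begin{proof}
Write $B_W=(1-\epsilon)G+B'$, where $0<\epsilon\leq1$ and $G\not\subset\Supp B'$. Set $\mu:=(2+4\epsilon)/q$. Lemma~\ref{l-curves}(3) gives $B'\cdot G\leq q\mu$, which implies (1).

Set $W_0:=W$ and $P_1:=P$. Let $W_i\to W_{i-1}$ be the blowup of $P_i$, let $E_i$ be its exceptional curve, and set $P_{i+1}:=E_i\cap G$. Let $r$ be the largest integer such that $S\to W$ factors through $W_r$. We may assume that $r\geq1$.

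Let $m_i$ be the multiplicity at $P_i$ of the strict transform of $B'$. Every $P_i$ has degree $q$, hence $m_1+\dots+m_r\leq\mu$. For $1\leq i\leq r$, we get
$$0\leq b(E_i)=m_1+\dots+m_i-i\epsilon\leq\mu-\epsilon\leq\frac2q.$$
Take a closed point $Q\in W_r$ over $P$ with $Q\neq P_{r+1}$. It does not lie on $G$, and it lies on at most two of the $E_i$. The strict transform of $B'$ has multiplicity at most $m_1\leq\mu$ at $Q$. Since $q\geq7$,
$$\mult_QB_{W_r}\leq2(\mu-\epsilon)+\mu=\frac6q-\Big(2-\frac{12}q\Big)\epsilon<1.$$
By Lemma~\ref{l-admissible}(3) and the maximality of $r$, the morphism $S\to W_r$ has no centre over $P$. Thus (2) holds.

Lift an affine coordinate of $G$ to a function on $W$ around $P$. It defines a morphism to $\mathbb A^1_k$ which is smooth at $P$ and has $G$ as a local section. On a regular surface, a section meets a fibre at a smooth point which is rational over the residue field. This applies to each $P_i$, hence (3) holds.
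\end{proof}

\begin{lem}\label{l-fibre}
Let $S\to\F_n$ be a birational morphism and let $t$ be a closed point of degree $q>1$ on the base $T=\PP^1_k$ of the ruling. Then the following hold.
\begin{enumerate}
\item Over a neighbourhood of $t$, the morphism $S\to\F_n$ is as in Lemma~\ref{l-nodal}.
\item Every component $E$ of the fibre $S_t$ satisfies $b(E)\leq\frac2q$.
\item If two components $E_1,E_2$ of $S_t$ meet, then $S$ dominates, over $T$, a regular surface whose only singular fibre is $E_1+E_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\to\F_n$ be a maximal sequence of blowups over $t$ which is as in Lemma~\ref{l-nodal} and through which $S\to\F_n$ factors. The fibre $W_t$ is a reduced tree of copies of $\PP^1_{k(t)}$. If it is reducible, then each leaf has self-intersection $-q$, and can be contracted to a regular point.

By contracting leaves, we can keep any given pair of adjacent components, or any given component $E$. In the latter case we reach a Hirzebruch surface (Lemma~\ref{l-mfs}). Applying Lemma~\ref{l-curves}(3) to a section of non-positive self-intersection, we get $q\,b(E)\leq2$. It therefore suffices to show that $S\to W$ has no centre $P$ on $W_t$. Let $F$ be a fibre over a $k$-rational point, so that $B\cdot F=2$.

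Suppose that $P$ lies on only one component of $W_t$. The maximality of $W$ gives $[k(P):k(t)]\geq p$. Hence the horizontal part of $B_W$ has multiplicity at most $\frac2p$ at $P$. We obtain $\mult_PB_W\leq\frac2q+\frac2p<1$, which is a contradiction.

Suppose that $P=E_1\cap E_2$ is a node. Blow up $P$, and contract the components of $W_t$ other than $E_1$ and $E_2$. We obtain a regular surface $W'$ dominated by $S$. Its only singular fibre is $E_1+2E+E_2$, and
$$E_1^2=E_2^2=-2q,\qquad E^2=-q,\qquad K_{W'}^2=8-2q<0.$$
By Lemma~\ref{l-curves}(2), there is a curve $C$ with $K_{W'}\cdot C>0$ and $b(C)>\frac13$. It is horizontal, and $d:=C\cdot F\leq5$. Hence $q_C=1$ and $C\simeq\PP^1_k$.

The number $C\cdot E_i$ is divisible by $q$, so it is zero by Lemma~\ref{l-curves}(4). Thus every ramification index of $C\to T$ over $t$ is even. This morphism is separable, as $d<p$. The Hurwitz formula yields
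$$2d-2\geq\frac{qd}2,$$
which is impossible for $q\geq7$.
\end{proof}

\subsection{Structure theorem}

\begin{thm}\label{t-structure}
The following hold.
\begin{enumerate}
\item $S_{\ok}$ is a normal surface with at worst singularities of type $A_n$.
\item Let $E$ be a curve on $S$ with $E^2<0$ and $q_E>1$. Then $K_S\cdot E\leq0$. If $p\geq11$, then $b(E)\leq\frac2{p-1}$.
\item If $p\geq11$, then every non-smooth point of $S$ either lies over a point $P$ as in Lemma~\ref{l-section}, or is a node of a fibre $S_t$ as in Lemma~\ref{l-fibre}.
\end{enumerate}
\end{thm}

\begin{proof}
We run a $K_S$-MMP (\cite[Theorem 1.1]{Tan18}). Each step contracts a curve to a regular point. By Lemma~\ref{l-mfs}, $S$ dominates $\PP^2_k$ or a Hirzebruch surface.

First we treat the case where there is a birational morphism $S\to\F_n$. Factor it as $S\to V\to\F_n$, where $V\to\F_n$ is a sequence of blowups of $k$-rational points and all the centres of $S\to V$ are inseparable. Then $V$ is smooth. Its fibres over $k$-rational points are unions of curves $G\simeq\PP^1_k$ with $G^2\leq0$. Lemma~\ref{l-section} applies to the centres on these fibres, and Lemma~\ref{l-fibre} applies to the other fibres.

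This proves (1) and (3). It also proves that $b(E)\leq\frac2p$ for every vertical curve $E$ with $q_E>1$. If $E$ is horizontal and $q_E>1$, then it has degree at least $p$ over the base, hence $b(E)\leq\frac2p$ again. Now (2) follows from Lemma~\ref{l-curves}(2).

In the remaining case, there is a birational morphism $S\to\PP^2_k$ without $k$-rational centres. Set $B_0:=B_{\PP^2}$, which has degree three.

\begin{claim}
Let $W$ be a regular surface between $S$ and $\PP^2_k$. Let $C$ be a curve on $W$ with $K_W\cdot C>0$ which is not exceptional over $\PP^2_k$. Then its image is a line or a smooth conic.
\end{claim}

\begin{proof}[Proof of Claim]
Let $d$ be the degree of the image. Set $c:=b(C)$ and $n:=-C^2/q_C\geq3$. We have $1-\frac2n<c\leq\frac3d$, hence $d\leq8$. Let $P_i$ be the points blown up by $W\to\PP^2_k$, including the infinitely near ones. Let $q_i$ be the degree of $P_i$ and let $m_i$ be the multiplicity of $C$ at $P_i$. Each $q_i$ is divisible by $p$, and
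$$K_W\cdot C=-3d+\sum q_im_i,\qquad C^2=d^2-\sum q_im_i^2.$$

Assume that $q_C=1$. Then $(K_W+C)\cdot C=-2$ implies that $p$ divides $(d-1)(d-2)$. If $d\leq2$, then we conclude by Lemma~\ref{l-conic}. Otherwise $(p,d)=(7,8)$. In this case $C^2\equiv1\pmod 7$, hence $n\geq6$ and $c>\frac23$. This contradicts $c\leq\frac38$.

Assume that $q_C>1$. Since $q_C$ divides $d$, we get $p=q_C=d=7$, and then $n=3$. The above formulas give $\sum q_im_i=28$ and $\sum q_im_i^2=70$. Thus $C$ passes through exactly two of the $P_i$, both of degree seven. We may label them so that $m_1=3$ and $m_2=1$. Multiplicities do not increase under blowups. Hence $P_1\in\PP^2_k$, and $P_2$ lies either on $\PP^2_k$ or on the exceptional curve $E_1$ of the blowup of $P_1$.

Write $B_0=cC+B'$, where $\deg B'=3-7c$. If $P_2\in\PP^2_k$, then $\mult_{P_2}B_0\leq3-6c<1$. Suppose that $P_2\in E_1$, and set $m:=\mult_{P_1}B'$. From $21m\leq B'\cdot C=7(3-7c)$ we get $m\leq1-\frac73c$. The multiplicity of the boundary at $P_2$ is then at most
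$$b(E_1)+c+m=(3c+m-1)+c+m\leq1-\tfrac23c<1.$$
Both cases contradict Lemma~\ref{l-admissible}(3).
\end{proof}

Let $P\in\PP^2_k$ be a centre, let $W_P$ be its blowup, and let $E_P$ be the exceptional curve. If $-K_{W_P}$ is not nef, then Claim provides a line or a smooth conic $G$ through $P$, and Lemma~\ref{l-section} applies.

Assume that $-K_{W_P}$ is nef. Then $K_{W_P}^2>0$, so $P$ has degree seven and $p=7$. From $-K_{W_P}\cdot B_{W_P}=2$ we get $b(E_P)\leq\frac27$. Suppose that $S\to W_P$ has a centre on $E_P$, and let $W$ be its blowup. As $K_W^2<0$, there is a curve $C$ with $K_W\cdot C>0$ and $b(C)>\frac13$. It is neither of the two exceptional curves. By Claim, it comes from a curve of degree $d\leq2$ through $P$. But then $K_{W_P}\cdot C=7-3d>0$, which is a contradiction. Thus $S\to\PP^2_k$ is a single blowup over $P$. One of the affine coordinates generates $k(P)$, hence Lemma~\ref{l-nodal} applies to the corresponding projection.

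This proves (1) and (3), as well as (2) for curves exceptional over $\PP^2_k$. Let $E$ be as in (2) and not exceptional. Claim gives $K_S\cdot E\leq0$. Assume that $p\geq11$. Since $E^2<0$, there is a centre $P$, and hence a smooth curve $G$ of degree $d\leq2$ through $P$. By Lemma~\ref{l-curves}(1) on $W_P$,
$$d\,b(G)>d\Big(1-\frac2{p-d^2}\Big)\geq1-\frac2{p-1}.$$
The image of $E$ has degree at least $p$. Therefore $p\,b(E)\leq3-d\,b(G)\leq\frac{2p}{p-1}$.
\end{proof}

\subsection{Curves with large coefficients}

The next result is needed only for pairs with non-zero boundary.

\begin{prop}\label{p-large}
Assume that $p\geq13$. Let $\Gamma$ be a regular curve on $S$ with $b(\Gamma)>\frac12$ which is not smooth over $k$. Then the following hold.
\begin{enumerate}
\item $b(\Gamma)\leq\frac23$, and $\Gamma_{\ok}$ is a reduced curve with only double points.
\item $S$ is smooth along $\Gamma$.
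\end{enumerate}
\end{prop}

\begin{proof}
Set $c:=b(\Gamma)$. Lemma~\ref{l-curves}(1) and Theorem~\ref{t-structure}(2) imply that $\Gamma^2\geq0$. Take any birational morphism from $S$ to a surface $S_0$ which is $\PP^2_k$ or $\F_n$. The image $\Gamma_0$ of $\Gamma$ is a curve. It is not a fibre of $\F_n$, by Lemma~\ref{l-fibre}(2).

We show (1). If $S_0=\PP^2_k$, then $\deg\Gamma_0\leq5$, and we project from a $k$-rational point outside $\Gamma_0$. If $S_0=\F_n$, then $\Gamma_0$ has degree at most three over the base. In both cases we get a finite morphism $\Gamma\to\PP^1_k$ of degree $d<p$. It is separable and tamely ramified, with trivial residue field extensions. Hence $\Gamma_{\ok}$ is integral.

Consider a point of $\Gamma$ with ramification index $e$, lying over a point of degree $q$ with uniformiser $\xi$. There, $\Gamma$ is \'etale locally given by $y^e=\xi$, so $\Gamma_{\ok}$ is given by $y^e=x^q$. At a singular point we have $e\geq2$ and $q\geq13$, hence
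$$p_a(\Gamma_0)\geq\tfrac12(e-1)(q-1)\geq6(e-1).$$
If $S_0=\PP^2_k$, then $\Gamma_0$ is a quintic, $e=2$ and $c\leq\frac35$.

Let $S_0=\F_n$. Write $\Gamma_0\sim d\sigma+\ell F$, where $\sigma^2=-n$ and $F$ is a fibre over a $k$-rational point. We have $d\in\{2,3\}$, $cd\leq2$ and $c\ell\leq n+2$. Thus $dn\leq\ell\leq2n+3$, and
$$p_a(\Gamma_0)=(d-1)\Big(\ell-1-\frac{dn}2\Big).$$
If $d=3$, then $n\leq3$ and $p_a(\Gamma_0)\leq n+4\leq7$. Hence $e=2$ and $c\leq\frac23$. If $d=2$, then $e=2$ and $\ell\geq n+7$. Hence $2\ell\geq3n+7$, and $c<\frac23$. This proves (1). We have also shown that, for every birational morphism $S\to\F_n$,
\begin{equation}\label{e-range}
\text{either }\ d=3\text{ and }2\leq n\leq3,\quad\text{or }\ d=2\text{ and }n\geq4.
\end{equation}

We show (2). Suppose that $S$ is not smooth at $Q\in\Gamma$. Since $c>\frac6{13}$, the point $Q$ does not lie over a point as in Lemma~\ref{l-section}. By Theorem~\ref{t-structure}(3), it is a node $E_1\cap E_2$ of the fibre over a point of degree $q\geq13$. Let $W$ be the surface given by Lemma~\ref{l-fibre}(3). Let $W\to\F_{n_i}$ be the contraction of $E_i$ and let $\sigma_i$ be the negative section of $\F_{n_i}$. Note that \eqref{e-range} holds for both $n_1$ and $n_2$, with the same $d$.

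The image of $E_i$ lies on $\Gamma$, so it does not lie on $\sigma_i$, by Lemma~\ref{l-section}(1). On $W$ we thus have
$$\sigma_i^2=-n_i,\qquad\sigma_i\cdot E_i=0,\qquad\sigma_i\cdot E_{3-i}=q.$$
In particular $\sigma_1\neq\sigma_2$, and $\sigma_1-\sigma_2-E_1$ is numerically a multiple of $F$. Hence $(\sigma_1-\sigma_2)^2=-q$. For $s:=\sigma_1\cdot\sigma_2$, this reads
$$n_1+n_2+2s=q.$$
As $q$ is odd, we may assume that $n_1>n_2\geq2$. Set $b_i:=b(\sigma_i)$. Adding the equations of Lemma~\ref{l-curves}(3) for $\sigma_1$ and $\sigma_2$, we obtain
$$(1-b_1)n_1+(1-b_2)n_2+(b_1+b_2)s\leq4.$$
If $s\geq2$, then the left hand side is at least $5-b_1>4$. If $s\leq1$, then $n_1\geq6$, so \eqref{e-range} gives $d=2$ and $n_2\geq4$. Since $b_1+b_2\leq2-2c<1$, the left hand side is at least $4(2-b_1-b_2)>4$. This contradiction proves (2).
\end{proof}

\section{Base change to the algebraic closure}

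\subsection{Main theorems}

\begin{thm}\label{t-log}
Let $k$ be a field of characteristic $p$. Let $(X,\Delta)$ be a weak log del Pezzo pair over $k$ with $H^0(X,\MO_X)=k$. Assume one of the following.
\begin{enumerate}
\item $p\geq7$ and $\Delta=0$.
\item $p\geq13$ and $\Delta$ has standard coefficients.
\end{enumerate}
Then $(X,\Delta)$ is geometrically klt.
\end{thm}

\begin{proof}
By \cite[Proposition 2.15]{Kol13}, we may assume that $k$ is separably closed. Let $W\to X$ be the minimal resolution. The crepant boundary $\Delta_W$ is effective. Starting from $W$, we blow up closed points at which the crepant boundary has multiplicity at least one, as long as there are any. The boundary stays effective. The process stops, because a klt pair has only finitely many exceptional divisors of non-positive discrepancy. We arrive at a weak log del Pezzo pair $(S,\Delta_S)$ with $S$ regular and
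\begin{equation}\label{e-terminal}
\mult_Q\Delta_S<1\quad\text{for every closed point }Q\in S.
\end{equation}
Choose an admissible pair $(S,B)$ as in Lemma~\ref{l-admissible}(1). By Theorem~\ref{t-structure}(1), $S_{\ok}$ is normal. The direct image of its structure sheaf is $\MO_{X_{\ok}}$ by flat base change, hence $X_{\ok}$ is normal. It remains to prove that $(S,\Delta_S)$ is geometrically klt.

We say that a closed point $x\in X$ is \emph{split} if the fibre $W_x$ contains a $k$-rational point.

\begin{step}\label{step-split}
Every curve on $S$ over a split point $x$ is isomorphic to $\PP^1_k$. It meets the other exceptional curves and the strict transform of $\Delta$ only at $k$-rational points.
\end{step}

\begin{proof}[Proof of Step~\ref{step-split}]
We prove this for each surface in the sequence from $W$ to $S$. On any of them, let $E\simeq\PP^1_k$ be an exceptional curve. Every component $\Gamma$ of $\Delta$ has $b(\Gamma)\geq\frac12$. Lemma~\ref{l-curves}(3) then gives $\Gamma\cdot E\leq3$, so $\Gamma$ meets $E$ only at $k$-rational points.

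If $x$ is singular, then some component of $W_x$ is $\PP^1_k$, by Lemma~\ref{l-curves}(1). Since $W_x$ is connected, Lemma~\ref{l-curves}(4) shows that all the components are $\PP^1_k$ and meet only at $k$-rational points. If $x$ is regular, then it is $k$-rational. Thus the assertion holds on $W$.

If the assertion holds on one surface, then the boundary has multiplicity less than one at every inseparable point over $x$. Hence the next centre over $x$ is $k$-rational, and the assertion holds on its blowup.
\end{proof}

\begin{step}\label{step-nonsplit}
No component of $\Delta_S$ lies over a non-split point $x$.
\end{step}

\begin{proof}[Proof of Step~\ref{step-nonsplit}]
Every curve $E$ on $S$ over $x$ has $q_E>1$. If $p\geq13$, then $b(E)\leq\frac16$ by Theorem~\ref{t-structure}(2). By the choice of $B$, the coefficient of $E$ in $\Delta_S$ is then less than $\frac16$.

Assume that $x$ is singular. Theorem~\ref{t-structure}(2), applied to $W$, shows that each component $E$ of $W_x$ has $K_W\cdot E=0$ and $E^2=-2q_E$. Suppose that $x\in\Supp\Delta$, so that $p\geq13$. Then some $E$ meets the strict transform of $\Delta$. Its coefficient $e$ in $\Delta_W$ satisfies
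$$0=(K_W+\Delta_W)\cdot E\geq-2eq_E+\tfrac12q_E,$$
which contradicts $e<\frac16$. Thus $x\notin\Supp\Delta$, and $\Delta_W=0$ around $W_x$.

Assume that $x$ is regular. A sum of standard coefficients which exceeds one is at least $\frac76$. If $\mult_x\Delta>1$, then the first blowup gives a curve with coefficient at least $\frac16$, which is impossible. Thus $\mult_x\Delta\leq1$, and every blowup over $x$ gives a curve with coefficient zero.
\end{proof}

\begin{step}\label{step-klt}
The pair $(S,\Delta_S)$ is geometrically klt at every closed point $Q$.
\end{step}

\begin{proof}[Proof of Step~\ref{step-klt}]
If $Q$ is $k$-rational, then $S$ is smooth at $Q$ and \eqref{e-terminal} persists over $\ok$. If $Q\notin\Supp\Delta_S$, then we apply Theorem~\ref{t-structure}(1). Hence we may assume that $Q$ is an inseparable point of $\Supp\Delta_S$.

By \eqref{e-terminal}, the strict transforms of the components of $\Delta$ are regular and pairwise disjoint. By Step~\ref{step-split} and Step~\ref{step-nonsplit}, exactly one component $\Gamma$ of $\Delta_S$ passes through $Q$. If $\Gamma$ is smooth, then the pair is log smooth at $Q$, and we are done.

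Otherwise $\Gamma$ is the strict transform of a component of $\Delta$, and Proposition~\ref{p-large} applies. The coefficient of $\Gamma$ in $\Delta$ is less than $b(\Gamma)\leq\frac23$, so it equals $\frac12$. Over $\ok$, the pair is locally a smooth surface together with one half of a reduced curve of multiplicity at most two. Such a pair is klt.
\end{proof}

The theorem follows from Step~\ref{step-klt}.
\end{proof}

\begin{thm}\label{t-main}
Theorem~\ref{intro-main} holds.
\end{thm}

\begin{proof}
We may assume that $k$ is separably closed. Applying Theorem~\ref{t-structure}(1) to the minimal resolution, we see that $X_{\ok}$ is normal.

Choose a klt boundary $B\equiv-K_X$, and run a $(K_X+(1+\epsilon)B)$-MMP for small $\epsilon>0$. This is a $(-K_X)$-MMP $h:X\to Z$. Hence $(Z,0)$ is a weak log del Pezzo pair, and $K_X+N=h^*K_Z$ for some $N\geq0$. By Theorem~\ref{t-log}, $Z_{\ok}$ is klt. Therefore $(X_{\ok},N_{\ok})$ is a weak log del Pezzo pair.
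\end{proof}

\subsection{Counterexamples in small characteristic}\label{ss-examples}

Let $k$ be any imperfect field of characteristic $p$, and fix $a\in k\setminus k^p$.

\begin{ex}
Let $(p,r)$ be one of $(2,5)$, $(3,4)$ and $(5,3)$. On $\PP^1_k\times\PP^1_k$ with coordinates $x,y$, take the curve $H=\{x^p=a\}$ and $r$ distinct curves $G_i=\{y=c_i\}$ with $c_i\in k$. Let $S$ be the blowup of the $r$ points $H\cap G_i$. The strict transforms of these curves are regular and pairwise disjoint. Hence $(S,N)$ is klt for
$$N:=\Big(1-\frac2r\Big)H+\Big(1-\frac2p\Big)\sum G_i.$$
Let $F_x$ and $F_y$ be the classes of $\{x=0\}$ and $\{y=\infty\}$. We have
$$-(K_S+N)\sim_{\Q}\Big(\frac2p+\frac2r-1\Big)L,\qquad L:=H+rF_y\sim\sum G_i+pF_x.$$
The scalar is positive, $L$ is base point free, and $L^2=pr$. The birational morphism $h:S\to X$ associated with $L$ contracts $H$ and the $G_i$. Thus $K_S+N=h^*K_X$, and $X$ is a klt del Pezzo surface.

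As in Lemma~\ref{l-nodal}, $S_{\ok}$ is normal. The support of $H_{\ok}$ has coefficient $p(1-\frac2r)>1$ in $N_{\ok}$. Hence $X_{\ok}$ is normal but not log canonical.
\end{ex}

\begin{ex}
Let $p\in\{7,11\}$. On $X=\PP(1,1,p)$ with coordinates $x,w,y$, set
$$\Delta:=\tfrac12\{y=0\}+\tfrac23\{y=x^p-aw^p\}.$$
The two curves avoid the vertex, and their equations generate the maximal ideal at their only common point. Thus $(X,\Delta)$ is klt. Since $\frac76p<p+2$, the divisor $-(K_X+\Delta)$ is ample. Over $\ok$, the two curves have contact of order $p$. The weighted blowup with weights $(1,p)$ has log discrepancy $1+p-\frac76p<0$. Hence $(X_{\ok},\Delta_{\ok})$ is not log canonical.
\end{ex}

\section{Miscellaneous results}

\subsection{General fibres}

\begin{rem}\label{r-spread}
Consider a family of pairs of dimension at most three over a variety $Z$ defined over an algebraically closed field. If the geometric generic fibre is klt, then so are the general closed fibres. Indeed, a log resolution of the geometric generic fibre (\cite{CP19}) is defined over a finite extension of $K(Z)$. It extends to a simultaneous log resolution, with constant discrepancies, over a variety which is quasi-finite and dominant over $Z$.
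\end{rem}

\begin{cor}\label{c-fibres}
Let $\pi:V\to Z$ be a projective morphism of normal varieties over an algebraically closed field of characteristic $p\geq7$, with $\pi_*\MO_V=\MO_Z$ and $\dim V-\dim Z=2$. Assume that $(V,\Delta)$ is klt and that $-(K_V+\Delta)$ is $\pi$-nef and $\pi$-big. Then a general fibre $V_z$ is a surface of del Pezzo type. If $p\geq13$ and $\Delta$ has standard coefficients, then $(V_z,\Delta|_{V_z})$ is klt.
\end{cor}

\begin{proof}
By Theorem~\ref{t-main}, the geometric generic fibre has a klt boundary with anti-ample log canonical divisor. This boundary is defined over a finite extension of $K(Z)$, and ampleness is an open condition. Thus Remark~\ref{r-spread} gives the first assertion. The second follows in the same way from Theorem~\ref{t-log}.
\end{proof}

\subsection{Vanishing theorems}\label{ss-vanishing}

Over perfect fields, the following theorem is \cite[Theorem 1.1]{ABL22}; see also Remark~\ref{r-bhutani}. Base change alone does not prove it, since $(X,\Delta)$ need not be geometrically klt.

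\begin{thm}\label{t-kvv}
Let $X$ be a surface of del Pezzo type over a field $k$ of characteristic $p\geq7$. Let $(X,\Delta)$ be a klt pair and let $D$ be a $\Z$-divisor such that $D-(K_X+\Delta)$ is nef and big. Then $H^i(X,\MO_X(D))=0$ for $i>0$.
\end{thm}

\begin{proof}
We may assume that $H^0(X,\MO_X)=k$ and that $A:=D-(K_X+\Delta)$ is ample. By \cite[Lemma 2.8]{BT22} and \cite[Theorem 1.1]{Tan18}, we can run a $D$-MMP.

Let $f:X\to X'$ be a birational step. Then $f_*\MO_X(D)=\MO_{X'}(f_*D)$, because $D\geq f^*f_*D$. The higher direct images vanish by \cite[Theorem 3.3]{Tan18}, which is the Kawamata--Viehweg vanishing theorem for klt surfaces over a base of positive dimension. The hypotheses pass to $(X',f_*\Delta,f_*D)$. Hence we may assume that $X$ is the end result of the program.

If $X$ is a Mori fibre space over a curve, then all the direct images of $\MO_X(D)$ vanish. This follows from the same theorem and the fact that $D$ is negative on the fibres. In the other cases we apply \cite[Theorem 1.1]{ABL22} to $X_{\ok}$, which is of del Pezzo type by Theorem~\ref{t-main}. If $D$ is nef, we use a klt boundary $\Theta$ on $X_{\ok}$ such that $-(K_{X_{\ok}}+\Theta)$ is ample. If $\rho(X)=1$, then $D-K_X=A+\Delta$ is ample, and we use the zero boundary.
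\end{proof}

\begin{rem}\label{r-BK}
Bernasconi and Koll\'ar prove Grauert--Riemenschneider vanishing for excellent dlt threefold pairs whose closed points have perfect residue fields of characteristic $p>5$ (\cite[Theorem 3]{BK23}). As they point out in the proof, perfectness enters only through \cite[Theorem 1.1]{ABL22}. By Theorem~\ref{t-kvv}, this assumption can be dropped.

We need the following consequence. Let $f:Y\to X$ be a projective birational morphism of normal threefolds over a field of characteristic $p\geq7$, contracting a prime divisor $E$ to a closed point $x$. Assume that $(Y,E+\Delta_Y)$ is plt, and that $-E$ and $-(K_Y+E+\Delta_Y)$ are $f$-ample $\Q$-Cartier divisors. By \cite[Theorem 19]{BK23}, $E$ is normal and the sheaves $\MO_Y(-mE)$ are Cohen--Macaulay. By \cite[Proposition 7]{BK23} and Theorem~\ref{t-kvv}, we get $R^1f_*\MO_Y(-E)=0$ around $x$.
\end{rem}

\subsection{Bertini theorem}

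\begin{lem}\label{l-plt}
Let $(R,\m,\kappa)$ be a local ring of dimension two or three of a variety over an algebraically closed field of characteristic $p\geq7$. Set $X:=\Spec R$, and let $(X,\Delta)$ be a klt pair with standard coefficients. Then there are a projective birational morphism $f:Y\to X$ from a normal scheme and a $\Q$-Cartier prime divisor $E$ on $Y$ with the following properties, where $\Delta_Y:=f_*^{-1}\Delta$.
\begin{enumerate}
\item $E$ is the reduced closed fibre, and $f$ is an isomorphism outside $E$.
\item $K_Y+E+\Delta_Y=f^*(K_X+\Delta)+aE$ for some $a>0$.
\item $E$ is normal and $H^0(E,\MO_E)=\kappa$.
\item $\Delta_E:=\Diff_E(\Delta_Y)$ has standard coefficients, $(E,\Delta_E)$ is klt, and $-(K_E+\Delta_E)$ is ample.
\end{enumerate}
\end{lem}

\begin{proof}
We follow the usual construction of a plt blowup (cf.\ \cite[Lemma 1]{Xu14}). We may replace $X$ by an affine variety of dimension $\dim R$ over an infinite $F$-finite field, and $\m$ by a closed point $x$.

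Take a projective log resolution $g:W\to X$ of $(X,\Delta)$ and $\m$ which has an effective exceptional divisor $F$ with $-F$ ample (\cite{CP19}, \cite{KW21}). Write $\m\MO_W=\MO_W(-Z)$. Let $M$ be a small general perturbation of $Z+\epsilon F$ with the same support, where $0<\epsilon\ll1$. Then $-M$ is ample. Among the components of $M$, the ratio of the log discrepancy to the coefficient in $M$ attains its minimum $t$ at a unique divisor $E$, and $E$ lies over $x$. For a general $A\sim_{\Q}-tM$ with small coefficients, the pair $(X,\Delta+g_*A)$ is log canonical and $E$ is its only log canonical place.

For small $\delta>0$, the pair $(X,\Delta+(1-\delta)g_*A)$ is klt and $E$ has negative discrepancy. By the minimal model program (\cite{Tan18}, \cite{DW22}, \cite{BMP23}), we can extract $E$ alone and pass to the ample model $f:Y\to X$ of $-E$. Then (1) and (2) hold, and $(Y,E+\Delta_Y)$ is plt.

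The divisor $E$ is normal and $R^1f_*\MO_Y(-E)=0$. This follows from Remark~\ref{r-BK} in dimension three, and from \cite[Theorem 2.31]{Kol13} and \cite[Theorem 3.3]{Tan18} in dimension two. Hence $R\to H^0(E,\MO_E)$ is surjective, which gives (3). The assertion (4) follows from adjunction and the formula for the different (\cite[Section 4.1]{Kol13}).
\end{proof}

\begin{thm}\label{t-bertini}
Let $X\subset\PP^N$ be a quasi-projective variety of dimension $n\geq4$ over an algebraically closed field of characteristic $p\geq13$. Let $(X,\Delta)$ be a klt pair with standard coefficients. Then $(X\cap L,\Delta|_{X\cap L})$ is klt for a general linear subspace $L$ of codimension $n-3$.
\end{thm}

\begin{proof}
Let $X'$ be the geometric generic linear section. It is a threefold over an algebraic closure of the function field of the Grassmannian. The projection $g:X'\to X$ is flat, because the incidence variety is a Grassmann bundle over $X$.

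The fibres of $g$ are regular. Indeed, the fibre over $x$ is a localisation of the geometric generic linear section of the smooth locus of $\overline{\{x\}}$, and this section is smooth by the classical Bertini theorem. In particular $X'$ is normal. Set $\Delta':=g^*\Delta$. By adjunction, $K_{X'}+\Delta'$ is locally the pull-back of $K_X+\Delta$. By Remark~\ref{r-spread}, it suffices to show that $(X',\Delta')$ is klt at each closed point $z$.

Let $(R,\m,\kappa)$ be the local ring of $X$ at $g(z)$, and set $R':=\MO_{X',z}$. Flatness gives $\dim R\leq3$. If $\dim R\leq1$, then $X'$ and the support of $\Delta'$ are regular at $z$, and the coefficients are unchanged. Hence we may assume that $\dim R\geq2$. Take $f:Y\to\Spec R$ and $E$ as in Lemma~\ref{l-plt}, and denote the base change to $R'$ by a prime.

We first check that $(E',\Delta'_E)$ is klt. This pair is the base change of $(E,\Delta_E)$ from $\kappa$ to the regular local ring $R'/\m R'$. If $\dim R=3$, then this ring is an algebraically closed field, and we apply Theorem~\ref{t-log}. If $\dim R=2$, then $E$ is a smooth conic over $\kappa$. Moreover $\Supp\Delta_E$ has degree at most three, so it is \'etale over $\kappa$. Hence $E'$ and the pull-back of $\Supp\Delta_E$ are regular, and the pair is klt.

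Next, $Y'$ is normal. It is $S_2$, because $Y'\to Y$ is flat with Gorenstein fibres. It is normal outside $E'$, where it agrees with $\Spec R'$. It is regular at the generic point of $E'$, where $E'$ is reduced and Cartier.

Flat base change for dualising sheaves gives
$$K_{Y'}+E'+\Delta'_Y=f'^*(K_{X'}+\Delta')+aE'.$$
It also gives $\Diff_{E'}(\Delta'_Y)=\Delta'_E$, since the different is determined by the residue isomorphism at the generic point (\cite[Definition 4.2]{Kol13}). Inversion of adjunction for threefolds over perfect fields (\cite[Corollary 1.5]{HW22}) shows that $(Y',E'+\Delta'_Y)$ is plt around $E'$. As $a>0$ and $E'$ contains the fibre over $z$, the pair $(X',\Delta')$ is klt at $z$.
\end{proof}

\end{document}
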